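\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}
\usepackage[noend]{algpseudocode}
\usepackage{algorithm}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\err}{\mathsf{err}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calT}{\mathcal{T}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{hypothesis}{Hypothesis}

\begin{document}
\algrenewcommand\algorithmicrequire{\textbf{Input:}}
\algrenewcommand\algorithmicensure{\textbf{Output:}}

\title{A Tight Time--Approximation Trade-off for the\\ Group Steiner Tree Problem on Trees}
\author{Claude}
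\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the group Steiner tree problem, the input is a rooted graph with $n$ nodes and edge costs, together with $k$ groups of nodes. The task is to connect the root to some node of every group as cheaply as possible. For trees, Garg, Konjevod and Ravi [SODA 1998] gave a polynomial-time $O(\log n\log k)$-approximation. For $k=n$, the known lower bounds stop at $\log^2 n/\log\log n$, a ratio attainable in quasi-polynomial time. We close this gap: no polynomial-time algorithm achieves ratio $o(\log^2 n)$ on unit-cost trees, provided that satisfiability of polynomial-size formulas requires randomized time exponential in the number of variables. Under the same assumption, the best ratio on trees in time $n^q$ is $\Theta(\log^2 n/\log q)$ for every large constant $q$. Earlier reductions place a whole hard instance at each level of the tree. Ours spreads a witness over many levels, and uses a hierarchy of tests that forces a solution to remain consistent with choices that its root-to-leaf paths do not record.
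\end{abstract}

\section{Introduction}

An instance $\mathcal I$ of the group Steiner tree problem consists of an undirected graph with $n$ nodes and non-negative edge costs, a root, and $k\ge 2$ sets of nodes called groups. A solution is a tree that contains the root and meets every group, and $\opt$ denotes the minimum cost of a solution. The problem contains set cover even when the graph is a star. Garg, Konjevod and Ravi \cite{GKR00} gave an $O(\log n\log k)$-approximation for trees. Very recently, Hajiaghayi and Yun \cite{HY26} obtained this ratio on all graphs, and Belgi and Nutov \cite{BN26} refined it to $O(\log\min\{n,k\}\log k)$. For $k=n$, all of these ratios are $O(\log^2 n)$.

Halperin and Krauthgamer \cite{HK03} ruled out ratio $\log^{2-\varepsilon}n$ on trees, unless $\mathsf{NP}$ has quasi-polynomial Las Vegas algorithms. Grandoni, Laekhanukit and Li \cite{GLL19} raised the bound to $\Omega(\log^2 n/\log\log n)$, assuming the Projection Games Conjecture and $\mathsf{NP}\not\subseteq\bigcap_{\varepsilon>0}\mathsf{ZPTIME}(2^{n^\varepsilon})$. They also matched this bound in quasi-polynomial time. The correct ratio for polynomial time was therefore undetermined, and any stronger lower bound has to tell the two running times apart. We determine this ratio under the following assumption. A Boolean circuit of fan-in two with $N$ inputs is \emph{shallow} if its depth is at most $N^{1/20}$.

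\begin{hypothesis}\label{hyp}
For some $\varepsilon_0>0$, no bounded-error randomized algorithm decides satisfiability of shallow circuits with $N$ inputs in time $O(2^{\varepsilon_0N})$.
\end{hypothesis}

The hypothesis holds as soon as one of the following problems needs randomized time $2^{\Omega(N)}$ in the worst case: satisfiability of polynomial-size formulas on $N$ variables, subset sum with $N$ integers of polynomial length, or binary syndrome decoding with block length $N$. The recent refutations of the Exponential Time Hypothesis (see \cite{MIT26}) concern CNF formulas of bounded width, and to our knowledge they do not extend to these problems.

\begin{theorem}\label{thm:main}
Under Hypothesis \ref{hyp}, there is $c>0$ such that, for every constant $q\ge2$, no randomized algorithm with running time $O(n^q)$ approximates the group Steiner tree problem within
\[c\cdot\frac{\log^2 n}{\log q},\]
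even on unit-cost trees with $n$ nodes and $n$ groups. In particular, these instances admit no polynomial-time $o(\log^2 n)$-approximation.
\end{theorem}

Thus the algorithms of \cite{GKR00,HY26,BN26} are optimal up to a constant factor for $k=n$, on every graph class that contains the trees. We do not know whether $\mathsf{FPT}\ne\mathsf{W}[1]$ suffices for this conclusion. Our reduction also applies under the randomized Satisfiability Hypothesis, or Weak ETH, which excludes time $O(2^{N^{1-\varepsilon}})$ for 3-SAT on $N$ variables, for every $\varepsilon>0$ \cite{MIT26}. It then separates polynomial from quasi-polynomial time.

\begin{theorem}\label{thm:sh}
Under the randomized Satisfiability Hypothesis, the instances of Theorem \ref{thm:main} admit no polynomial-time $O(\log^2n/\log\log n)$-approximation.
\end{theorem}

Known algorithmic techniques show that the dependence on $q$ in Theorem \ref{thm:main} is the right one.

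\begin{theorem}\label{thm:alg}
For every integer $2\le q\le n$, the group Steiner tree problem on trees has a randomized $O(\log n\log k/\log q)$-approximation with running time $n^{O(q)}|\mathcal I|^{O(1)}$.
\end{theorem}

The reduction of \cite{HK03} stacks $h$ levels, each a copy of one label cover instance, and creates a gap of order $h\log k$. To be hard for time $n^{O(1)}$, that instance needs more than $\log n$ variables. The tree then has degree above $\log n$, which limits $h$ to $\log n/\log\log n$. We distribute an encoded witness over a sequence of levels of small degree. At each of them the solution fixes a few bits, of which a root-to-leaf path records only a sample. The difficulty is to make the solution remember the other bits until the witness is verified. We use a test under which the leaves that contradict earlier answers serve only an exponentially small fraction of the groups. Tests of polylogarithmic length can then enforce consistency over long distances, and a binary hierarchy of them increases $\log n$ by only a constant factor. Section \ref{sec:reduction} contains the reduction, and Section \ref{sec:alg} contains the algorithm.

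\subsection{Related Work}

On trees, Chekuri, Even and Kortsarz \cite{CEK06} gave a combinatorial algorithm with a slightly larger ratio than that of \cite{GKR00}. Chekuri and P\'al \cite{CP05} treated general graphs in quasi-polynomial time, and Cygan, Kortsarz and Laekhanukit \cite{CKL18} studied subexponential running times. Halperin, Kortsarz, Krauthgamer, Srinivasan and Wang \cite{HKKSW07} proved an integrality gap of $\Omega(\log^2k)$ for the flow relaxation. From \cite{HKKSW07,HK03} we take the use of random groups, of edge costs that decrease geometrically with depth, and of bounds on coverage in terms of cost divided by squared height.

Hajiaghayi and Yun \cite{HY26} also prove strong lower bounds for the directed Steiner tree problem, some of them from the exponential hardness of syndrome decoding. Their paths store a partial view of each choice, a false claim about a choice reaches few terminals, and independent copies multiply the loss. The test in Section \ref{sec:swap} is of the same kind. Their construction relies on paths that merge, which a tree does not have.

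Interactive proofs with an oracle whose length depends only on the witness are due to Kalai and Raz \cite{KR08}, and Ron-Zewi and Rothblum \cite{RR20} achieved linear length. Lemma \ref{lem:proof} is a simple variant with the parameters that we need. It combines the protocol of Goldwasser, Kalai and Rothblum \cite{GKR15} with the column test of Ames, Hazay, Ishai and Venkitasubramaniam \cite{AHIV17}.

\section{Preliminaries: Layered Trees and Proof Systems}

Logarithms are binary, and $[t]=\{1,\dots,t\}$. A \emph{layered tree} with $h$ levels is given by non-empty finite sets $Q_1,\dots,Q_h$ of \emph{questions} and $A_1,\dots,A_h$ of \emph{answers}. Its nodes at depth $j$ are the sequences in $Q_1\times A_1\times\dots\times Q_j\times A_j$, and the parent of a node is obtained by deleting the last question and answer. A node $v$ at depth $j$ has \emph{weight}
\[\mu(v)=\frac{1}{|Q_1|\cdots|Q_j|}.\]
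Subtrees always contain the root, and $\mu(S)$ is the total weight of the nodes of a subtree $S$. A \emph{strategy} is a subtree in which every node of depth less than $h$ has exactly one child for each question. Its leaves have total weight one, and its nodes have total weight $h+1$. A public-coin protocol is a layered tree whose questions are the verifier's coins, whose answers are the prover's messages, and whose strategies are the provers. We write $T\circ T'$ for the layered tree with the levels of $T$ followed by those of $T'$.

A \emph{table} on a finite set $Y$ of \emph{cells} is a map $\sigma:Y\to\{0,1\}$. A layered tree \emph{reads $t$ cells of $Y$} if $Q_1\times\dots\times Q_h$ is identified with $Y^t\times\Omega$ for some set $\Omega$, and every leaf carries a \emph{report} $\beta\in\{0,1\}^t$. For a leaf $v$ with questions $(y,\rho)\in Y^t\times\Omega$, let $\err_\sigma(v)$ be the fraction of indices $j$ with $\beta_j\ne\sigma(y_j)$. The simplest example is the \emph{tuple level} $L(Y,t)$: it has one level, with questions $Y^t$ and answers $\{0,1\}^t$, and the report is the answer. If $T'$ reads $t$ cells of $Y$, then so does $T\circ T'$, with the same reports.

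We use two known results. For a vector $g$ of length $2^j$ over a field, $\widehat g$ denotes its multilinear extension in $j$ variables.

\begin{lemma}[{\cite{GKR15}; see \cite[Section 4.6]{Tha22}}]\label{lem:gkr}
Let $C$ be a Boolean circuit of fan-in two with $N$ inputs and depth at most $d$, where $N$ is a power of two and $d\ge\log N$. Let $\FF$ be a finite field of characteristic two. There is a public-coin protocol that exchanges $O(d^2)$ elements of $\FF$. Its verifier sees only $C$, runs in time polynomial in $2^d$ and $\log|\FF|$, and either rejects or outputs a pair $(r,v)\in\FF^{\log N}\times\FF$. For every $W\in\{0,1\}^N$:
\begin{enumerate}[label=(\alph*)]
\item If $C(W)=1$, some prover makes the verifier always output a pair with $\widehat W(r)=v$.
\item If $C(W)=0$, every prover makes it output such a pair with probability $O(d^2/|\FF|)$.
\end{enumerate}
\end{lemma}

\begin{lemma}[\cite{LY94,Raz98}; see \cite{AL96}]\label{lem:sc}
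Given a circuit $C$ and an integer $\ell\ge2$, one can compute in time $2^{O(\ell)}|C|^{O(\log\ell)}$ a set system and an integer $K\ge1$ with the following property. If $C$ is satisfiable, then $K$ sets cover the universe. Otherwise, every cover has more than $\ell K$ sets.
\end{lemma}

\section{The Random Groups and the Reduction}\label{sec:reduction}

Throughout this section, $C$ is a shallow circuit with $N$ inputs, and $\gamma=1/400$. We assume that $N$ is a sufficiently large power of $16$. Adding unused inputs achieves this at the cost of a factor of at most $16$ in $N$. Our first lemma verifies $C$ against a table of linear size. Sections \ref{sec:probes}--\ref{sec:memory} construct random groups that commit a solution to such a table, and Section \ref{sec:final} proves Theorems \ref{thm:main} and \ref{thm:sh}.

\begin{lemma}\label{lem:proof}
In time $2^{O(N^{7/8})}$ one can construct a set $X$ of $16N$ cells, a layered tree $\Pi$ with $R=O(N^{1/10})$ levels that reads $t^*=\lceil N^{1/8}\rceil$ cells of $X$, and a set of \emph{accepting} leaves of $\Pi$, such that:
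\begin{enumerate}[label=(\alph*)]
\item If $C$ is satisfiable, there are a table $\sigma$ and a strategy all of whose leaves are accepting and have $\err_\sigma=0$.
\item If $C$ is unsatisfiable, then for every table $\sigma$ and every strategy, the accepting leaves of the strategy with $\err_\sigma\le\gamma$ have total weight less than $N^{-3R}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N_1=N^{3/4}$, $N_2=N^{1/4}$ and $|\FF|=2^{8N_2}$. We view an assignment as a binary $N_1\times N_2$ matrix $W$. For a matrix $Z$ with $N_1$ rows and $r\in\FF^{\log N_1}$, let $Z_c$ be column $c$ of $Z$, and let $Z[r]$ be the vector with entries $\widehat{Z_c}(r)$. Then $\widehat W(r,r')=\widehat{W[r]}(r')$.

Let $\Enc$ denote binary linear codes of rate $1/4$ and relative distance greater than $1/5$, for messages of lengths $N_1$ and $N_2$. The greedy Gilbert--Varshamov construction finds them in time $2^{O(N_1)}$. Their generator matrices define codes of the same distance over $\FF$. Let $\overline W$ be obtained by encoding every row of $W$, so that $\overline W[r]=\Enc(W[r])$. Encoding every column of $\overline W$ gives a table on $X=[4N_1]\times[4N_2]$. The tree $\Pi$ is the following protocol, and a leaf is accepting if all checks pass.
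\begin{enumerate}[label=(\arabic*)]
\item Run the protocol of Lemma \ref{lem:gkr}, and check that it outputs a pair $((r_1,r'),v)$.
\item The verifier sends a uniform $r_0\in\FF^{\log N_1}$, and the prover sends $u_0,u_1\in\FF^{N_2}$. Check that $\widehat{u_1}(r')=v$.
\item The verifier sends uniform column indices $c_1,\dots,c_{t^*}\in[4N_2]$, and the prover sends $g_1,\dots,g_{t^*}\in\{0,1\}^{N_1}$. Check that $\widehat{g_j}(r_i)=\Enc(u_i)_{c_j}$ for all $j$ and for $i=0,1$.
\item The verifier sends uniform row indices $d_1,\dots,d_{t^*}\in[4N_1]$. The cells read are $y_j=(d_j,c_j)$, and the report is $\beta_j=\Enc(g_j)_{d_j}$.
\end{enumerate}
A transcript has $O(N^{7/8})$ bits, which gives the time bound. For (a), take a satisfying $W$ and its table, follow Lemma \ref{lem:gkr}(a), and send $u_i=W[r_i]$ and $g_j=\overline W_{c_j}$.

For (b), define a matrix $Z$ by letting $Z_c$ be a message whose codeword is closest to column $c$ of $\sigma$. Call $J\subseteq[4N_2]$ \emph{consistent} if $Z$ agrees with some $\overline W$ on the columns in $J$, and \emph{large} if it contains at least $9/10$ of the columns. By the distance of the code, at most one $W$ makes some large set consistent. Call it $W^*$, and choose $W^*$ arbitrarily if there is none.

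We exclude two events. The first is that step (1) outputs a pair with $\widehat{W^*}(r_1,r')=v$. Since $C(W^*)=0$, this has probability $O(N^{1/10}/|\FF|)$. The second is that $Z[r_0]$ agrees with a codeword on some inconsistent set $J$. For such a set, some row of $Z$ restricted to $J$ is outside the punctured code. Hence there is a parity check $\lambda\in\{0,1\}^J$ of that code with $g=\sum_{c\in J}\lambda_cZ_c\ne0$. Agreement on $J$ implies $\widehat g(r_0)=0$. By the Schwartz--Zippel lemma and a union bound over $J$, the second event has probability at most $2^{4N_2}\log N_1/|\FF|$.

Suppose that neither event occurs and that the first two checks pass. Let $J$ be the set of columns on which $Z[r_i]$ agrees with $\Enc(u_i)$ for both $i=0,1$. It is consistent. If it were large, the codewords $\Enc(u_1)$ and $\Enc(W^*[r_1])$ would agree on it and hence be equal, giving $v=\widehat{W^*}(r_1,r')$. So more than $1/10$ of the columns lie outside $J$. If $c_j\notin J$, the third check forces $g_j\ne Z_{c_j}$, and then $\Enc(g_j)$ differs from column $c_j$ of $\sigma$ in more than $1/10$ of its cells. Apply Hoeffding's inequality to step (3) and then to step (4). Except with probability $2^{-\Omega(t^*)}$, at least $t^*/20$ of the $c_j$ lie outside $J$, and either a check fails or the report has more than $t^*/400$ errors. The weight in (b) is therefore $2^{-\Omega(N^{1/8})}$, which is less than $N^{-3R}$.
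\end{proof}

\subsection{Probes and Their Potential}\label{sec:probes}

A \emph{probe} on a layered tree is a random set of leaves; our groups will be samples of probes. Given probes $\calG$ on $T$ and $\calG'$ on $T'$, the probe $\calG\circ\calG'$ on $T\circ T'$ samples $\calG$, samples $\calG'$ independently below each leaf obtained, and returns the union of the latter samples. On a single level, the \emph{free probe} picks a uniform question and returns all leaves with that question. On several levels, it is the composition of the free probes of the levels. It contains each leaf $v$ with probability $\mu(v)$, and it always meets every strategy.

\begin{definition}
Let $\calG$ be a probe on $T$, and let $z$ assign a value $z_v\in[0,1]$ to every leaf. Define
\[\Phi_\calG(z)=1-\Big(\EE\prod_{v\in\calG}(1-z_v)^2\Big)^{1/2}.\]
Let $w(z)$ be the total weight of the internal nodes that have a descendant leaf $v$ with $z_v>0$. For a non-negative function $\kappa$ on the leaves and $p\ge0$, we say that $\calG$ has \emph{multiplier $\kappa$ and price $p$ at $z$} if
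\[\Phi_\calG(z)\le\sum_v\mu(v)\kappa(v)z_v+p\cdot w(z).\]
\end{definition}

If $z$ indicates the leaves of $T$ that lie in a subtree $S$, then
\begin{equation}\label{eq:hit}
\Pr(\calG\cap S\ne\emptyset)=1-(1-\Phi_\calG(z))^2\le2\Phi_\calG(z).
\end{equation}
We therefore look for small multipliers at a small price. We obtain them by reweighting the random choices of a probe, according to the following rules.

\begin{proposition}\label{prop:rules}
Let $T$ have at least one level. Suppose that the probe $\calG$ on $T$ first draws $\omega$ and then samples a probe $\calG_\omega$. Let $f=f(\omega)\ge0$ satisfy $\EE f=1$.
\begin{enumerate}[label=(\alph*)]
\item We have $\Phi_\calG(z)\le\EE[f\,\Phi_{\calG_\omega}(z)]+\frac12\Var(f)\,w(z)$. In particular, a mixture of probes has the average of their multipliers and the average of their prices.
\item If $\omega$ determines $\calG$, then $\calG$ has multiplier $\EE[f\cdot\mathbf 1(v\in\calG)]/\mu(v)$ and price $\frac12\Var(f)$ at every $z$. In particular, the free probe has multiplier $1$ and price $0$.
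\item Let $\calG'$ be a probe on $T'$ and let $z$ be defined on $T\circ T'$. For a leaf $u$ of $T$, let $z^u$ be the restriction of $z$ to the copy of $T'$ below $u$, and put $z'_u=\Phi_{\calG'}(z^u)$. Suppose that $\calG$ has multiplier $\kappa$ and price $p$ at $z'$, and that $\calG'$ has multiplier $\kappa_u$ and price $p'$ at each $z^u$. Then $\calG\circ\calG'$ has multiplier $\kappa(u)\kappa_u(v)$ and price $\max\{p,\ p'\max\kappa\}$ at $z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) is trivial for $z=0$, so assume $w(z)\ge1$. Write $\Psi=1-\Phi_{\calG_\omega}(z)\in[0,1]$. By the Cauchy--Schwarz inequality,
\[1-\Phi_\calG(z)=(\EE\Psi^2)^{1/2}\ge\frac{\EE[f\Psi]}{(1+\Var f)^{1/2}}\ge\EE[f\Psi]-\tfrac12\Var(f),\]
which is (a). The statement on mixtures is the case $f=1$. For a fixed set $G$ of leaves we have $\Phi_G(z)=1-\prod_{v\in G}(1-z_v)\le\sum_{v\in G}z_v$, so (b) follows from (a). For (c), independence gives $\Phi_{\calG\circ\calG'}(z)=\Phi_\calG(z')$. Substitute the bounds on $z'_u$ into the bound on $\Phi_\calG(z')$. Since $z'_u>0$ only if $z^u\ne0$, we have $w(z')+\sum_u\mu(u)w(z^u)\le w(z)$, which gives the stated price.
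\end{proof}

\subsection{The Swap Test}\label{sec:swap}

The next probe compares the answer at a tuple level with a report given later. Each tested cell is asked either early or late, and the two alternatives require opposite values.

\begin{algorithm}[H]
\caption{Swap Test}\label{alg:swap}
\begin{algorithmic}[1]
\Require A tree $L(Y_0,t)\circ T'$, where $T'$ reads $t'\ge t$ cells of a set $Y\supseteq Y_0$.
\Ensure A set $\calG$ of leaves.
\State Draw, uniformly and independently, $x\in Y_0^t$, a question sequence $(y,\rho)$ of $T'$, an injection $\pi:[t]\to[t']$, and $a\in\{0,1\}^t$.
\State Let $J=\{i\in[t]:y_{\pi(i)}\in Y_0\}$ and $\calG=\emptyset$.
\For{every $I\subseteq J$}
\State Obtain $(x^I,y^I)$ from $(x,y)$ by exchanging $x_i$ and $y_{\pi(i)}$ for all $i\in I$.
\State Add to $\calG$ every leaf with questions $(x^I,y^I,\rho)$ whose first answer $\alpha$ and report $\beta$ satisfy $\alpha_i=a_i$ for all $i\in J\setminus I$ and $\beta_{\pi(i)}\ne a_i$ for all $i\in I$.
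\EndFor
\end{algorithmic}
\end{algorithm}

Fix a table $\sigma$ on $Y_0$ and let $\nu=|Y_0|/|Y|$. For a leaf $v$ with questions $(x,y,\rho)$, first answer $\alpha$ and report $\beta$, define the early and late error rates
\[e(v)=\frac{|\{i:\alpha_i\ne\sigma(x_i)\}|}{t},\qquad e'(v)=\frac{|\{j:y_j\in Y_0\text{ and }\beta_j\ne\sigma(y_j)\}|}{t'}.\]

\begin{lemma}\label{lem:swap}
Let $0\le\tau\le1/2$, $\delta>0$ and $\varepsilon=\exp(-\delta^2t/2)$. For every table $\sigma$, the swap test satisfies the following:
\begin{enumerate}[label=(\alph*)]
\item It always meets every strategy whose leaves all have $e=e'=0$.
\item If $Y_0=Y$, it has multiplier $1-\tau(e'-e)$ and price $\tau^2/2$ at every $z$.
\item It has multiplier $1-\tau(e'-\nu e-2\delta-4\varepsilon)$ and price $4\tau^2\varepsilon$ at every $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take $I=\{i\in J:\sigma(x_i)\ne a_i\}$. The leaf of the strategy with questions $(x^I,y^I,\rho)$ is added to $\calG$.

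Let $\omega$ be the random choice in line 1. For $i\in J$, put $\xi_i=1$ if $a_i=\sigma(x_i)$ and $\xi_i=-1$ otherwise. Put $\xi_i=0$ for $i\notin J$, and let $\Xi=\frac1t\sum_i\xi_i$. The $\xi_i$ are independent with mean zero, and $|J|$ is binomial with parameters $t$ and $\nu$.

Fix a leaf $v$. The exchanges do not alter which entries of $y$ lie in $Y_0$, so $v$ and $\pi$ determine the set $J$ in every run that adds $v$. For each $\pi$ and each $I\subseteq J$, exactly one value of $(x,y,\rho)$ and $(a_i)_{i\in J}$ causes $v$ to be added in iteration $I$. Given $\pi$, this value has probability $\mu(v)2^{-|J|}$. Let $\EE_v$ denote the average over these values, with $\pi$ uniform and $I$ a uniform subset of $J$. For every non-negative function $f$ of $\Xi$ and $|J|$, a union bound over $I$ gives
\begin{equation}\label{eq:posterior}
\EE[f\cdot\mathbf 1(v\in\calG)]\le\mu(v)\,\EE_v f.
\end{equation}
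Under $\EE_v$, an index $i\in J\setminus I$ has $\xi_i=-1$ exactly when the entry $\alpha_i$ of $v$ is wrong. An index $i\in I$ has $\xi_i=1$ exactly when the entry $\beta_{\pi(i)}$ of $v$ is wrong. Given $\pi$, the mean of $\xi_i$ for $i\in J$ is thus $\mathbf 1(\beta_{\pi(i)}\text{ is wrong})-\mathbf 1(\alpha_i\text{ is wrong})$. Let $\nu'$ be the fraction of the $t'$ late cells of $v$ that lie in $Y_0$. Each $\pi(i)$ is uniform in $[t']$, and so
\begin{equation}\label{eq:means}
\EE_v\,\Xi=e'-\nu'e,\qquad\EE_v\,|J|/t=\nu'.
\end{equation}

For (b), apply Proposition \ref{prop:rules}(b) with $f=1-\tau\Xi$, using \eqref{eq:posterior}, \eqref{eq:means} and $\nu'=1$. For (c), write $s_+=\max\{s,0\}$ and let
\[g=(\Xi-\delta)_++(|J|/t-\nu-\delta)_+,\qquad f=1-\tau(g-\EE g).\]
We have $0\le g\le2$, so $f\ge0$. Hoeffding's inequality gives $\Pr(g>0)\le2\varepsilon$, and hence $\EE g\le4\varepsilon$ and $\Var(f)\le8\tau^2\varepsilon$. By convexity and \eqref{eq:means},
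\[\EE_v\,g\ge e'-\nu'e+(\nu'-\nu)_+-2\delta\ge e'-\nu e-2\delta,\]
where we used $0\le e\le1$. Proposition \ref{prop:rules}(b) and \eqref{eq:posterior} now give (c).
\end{proof}

\subsection{The Memory Gadget}\label{sec:memory}

Fix an integer $m$ with $2\le2^m\le N$. We use the parameters
\[\theta_i=\frac{\gamma}{100}\,2^{i-m},\qquad t_i=t_0(i+1)^5\qquad(i\ge0),\]
\[\delta_i=\frac{\gamma}{100\,i^2},\qquad\eta_i=\delta_i+2\theta_i,\qquad\varepsilon_i=\exp(-\delta_i^2t_{i-1}/2)\qquad(i\ge1).\]
The exponent in $\varepsilon_i$ is proportional to $t_0\,i$. We can therefore fix the integer $t_0$ as an absolute constant such that
\begin{equation}\label{eq:eps}
\varepsilon_i\le\delta_i^2\,4^{-i}/8\qquad\text{for all }i\ge1.
\end{equation}

For $0\le i\le m$ and a set $Y$ whose size is a positive multiple of $2^i$, we define a layered tree $M_i(Y)$ and a probe $\calM_i(Y)$ on it. Let $M_0(Y)=L(Y,1)\circ L(Y,t_0)$. The probe $\calM_0(Y)$ is the free probe or the swap test, each with probability $1/2$. For $i\ge1$, split $Y$ into two fixed halves $Y_1,Y_2$ and let
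\[M_i(Y)=M_{i-1}(Y_1)\circ M_{i-1}(Y_2)\circ L(Y,t_i).\]
The probe $\calM_i(Y)$ is a mixture of three modes.
\begin{itemize}
\item The \emph{recursive mode} has probability $1-2\eta_i$. It composes $\calM_{i-1}(Y_1)$, $\calM_{i-1}(Y_2)$ and the free probe on the last level.
\item For $b=1,2$, \emph{test mode $b$} has probability $\eta_i$. Write $M_i(Y)=T\circ L(Y_b,t_{i-1})\circ T'$, where the middle factor is the last level of $M_{i-1}(Y_b)$. The mode composes the free probe on $T$ with the swap test on $L(Y_b,t_{i-1})\circ T'$.
\end{itemize}
Here $T'$ and $M_i(Y)$ read $t_i$ cells of $Y$ through their last level. The next lemma says that this last answer is penalized for its distance from a table that is fixed before the last question is known.

\begin{lemma}\label{lem:memory}
For every $z$ on $M_m(X)$, one can assign a table on $X$ to each parent of a leaf so that $\calM_m(X)$ has multiplier $1-\theta_m(\err(v)-\gamma/4)$ and price $3\theta_0^2$ at $z$. Here $\err(v)$ is taken with respect to the table of the parent of $v$.
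\end{lemma}

\begin{proof}
We prove by induction on $i$ the same statement for $\calM_i(Y)$, with multiplier $1-\theta_i(\err(v)-s_i)$ and price $p_i$, where
\[s_i=\sum_{j=1}^i(8\delta_j+5\theta_j)\le\frac\gamma4,\qquad p_i=\theta_0^2\Big(2+\sum_{j=1}^i\delta_j\Big)\le3\theta_0^2.\]

Let $i=0$, and consider the free probe first. Let $z'$ be the values that Proposition \ref{prop:rules}(c) assigns to the leaves $(x,\alpha)$ of $L(Y,1)$. For each $x\in Y$, let $\sigma(x)$ be an answer $\alpha$ that maximizes $z'_{x,\alpha}$, and give this table to all parents of leaves. Put $a_x=z'_{x,\sigma(x)}$ and $b_x=z'_{x,1-\sigma(x)}$. Since $a_xb_x\ge b_x^2\ge2\theta_0b_x-\theta_0^2$, we have
\[1-(1-a_x)(1-b_x)\le a_x+(1-2\theta_0)b_x+\theta_0^2.\]
The last term is needed only when $z'\ne0$, and then $w(z')\ge1$. Averaging over $x$ and using Proposition \ref{prop:rules}(a) and (c), we see that the free probe on $M_0(Y)$ has multiplier $1-2\theta_0e$ and price $\theta_0^2$. By Lemma \ref{lem:swap}(b), the swap test has multiplier $1-2\theta_0(e'-e)$ and price $2\theta_0^2$. Their mixture has multiplier $1-\theta_0e'=1-\theta_0\err(v)$ and price at most $p_0$.

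Let $i\ge1$, and consider the recursive mode. Following Proposition \ref{prop:rules}(c), pass the values $z$ up through the last level. Apply the induction hypothesis to every copy of $M_{i-1}(Y_2)$, pass the values up again, and apply it to $M_{i-1}(Y_1)$. This places a table $\sigma_1$ on $Y_1$ and a table $\sigma_2$ on $Y_2$ along the path to every leaf $v$. The table $\sigma_b$ sits at the node just above the last level of $M_{i-1}(Y_b)$. We give the parent of $v$ the union of $\sigma_1$ and $\sigma_2$. Let $e_b$ be the error rate, with respect to $\sigma_b$, of the answer at the last level of $M_{i-1}(Y_b)$, and let $\bar e=(e_1+e_2)/2$. The recursive mode has price $(1+\theta_{i-1})p_{i-1}$ and multiplier
\[\prod_{b=1}^2\big(1-\theta_{i-1}(e_b-s_{i-1})\big)\le1-\theta_i(\bar e-s_{i-1})+\theta_i^2/4.\]

In test mode $b$, each swap test starts at a node that holds a table $\sigma_b$. Apply Lemma \ref{lem:swap}(c) with this table, $\nu=1/2$, $\delta=\delta_i$ and $\tau=\theta_i/\eta_i\le1/2$. Since $4\varepsilon_i\le\delta_i$, the mode has price $4\tau^2\varepsilon_i$ and multiplier $1-\tau(e_b'-e_b/2-3\delta_i)$, where $e'_b$ is the late error rate. Note that $e_1'+e_2'=\err(v)$. The average multiplier of the three modes is at most
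\begin{align*}
&1-(1-2\eta_i)\theta_i(\bar e-s_{i-1})+\theta_i^2/4-\theta_i(\err(v)-\bar e-6\delta_i)\\
&\qquad\le1-\theta_i\big(\err(v)-s_{i-1}-2\eta_i-\theta_i/4-6\delta_i\big)\le1-\theta_i(\err(v)-s_i).
\end{align*}
Using $2\eta_i\ge\theta_{i-1}$, $\eta_i\ge\delta_i$, $\theta_i=2^i\theta_0$ and \eqref{eq:eps}, the average price is
\[(1-2\eta_i)(1+\theta_{i-1})p_{i-1}+8\theta_i^2\varepsilon_i/\eta_i\le p_{i-1}+\theta_0^2\delta_i=p_i.\qedhere\]
\end{proof}

We now attach the verifier of Lemma \ref{lem:proof}. The \emph{block} $B_m$ is the tree $M_m(X)\circ\Pi$. Its probe $\calB_m$ has two equally likely modes. The first composes $\calM_m(X)$ with the free probe on $\Pi$. The second composes the free probe on all but the last level of $M_m(X)$ with the swap test on $L(X,t_m)\circ\Pi$. This test is defined because $t_m=O(\log^5N)\le t^*$. In both modes we finally delete the leaves that are not accepting in $\Pi$.

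\begin{lemma}\label{lem:block}
If $C$ is unsatisfiable, then $\calB_m$ has multiplier $1-\gamma^2/400$ and price $4^{-m}$ at every $z$.
\end{lemma}

\begin{proof}
Deleting leaves from the probe amounts to setting their values to zero, which does not increase $w(z)$. It thus suffices to analyze the probe without deletions and to bound its multiplier on accepting leaves.

Fix a table $\sigma$, and call a leaf of $\Pi$ \emph{winning} if it is accepting and has $\err_\sigma\le\gamma$. We claim that the free probe on $\Pi$ has, at every $z$, price $2N^{-3}$ and a multiplier that is at most $1+1/N$ and vanishes on winning leaves. Let $\val$ be $1$ on winning leaves and $0$ on the other leaves. For an internal node $u$, let $\val(u)$ be the average over the questions $x$ of $\max_\alpha\val(u,x,\alpha)$. By Lemma \ref{lem:proof}(b), the root has value less than $N^{-3R}$. Call $x$ \emph{lucky} at $u$ if $\max_\alpha\val(u,x,\alpha)>N^3\val(u)$. The path to every winning leaf contains a lucky question. By Markov's inequality, the fraction $\lambda$ of lucky questions at $u$ is at most $N^{-3}$. Apply Proposition \ref{prop:rules}(b) to the level below $u$, with $f=0$ on lucky questions and $f=1/(1-\lambda)$ on the others. This gives multiplier $f$ and price $N^{-3}$. Composing the $R$ levels proves the claim, since $(1-N^{-3})^{-R}\le1+1/N$.

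In the first mode, pass the values up through $\Pi$ and apply Lemma \ref{lem:memory}. Then apply the claim to each copy of $\Pi$, with the table $\sigma$ that the lemma places above it. For a leaf of $B_m$, let $e$ and $e'$ be the error rates, with respect to $\sigma$, of the last answer in $M_m(X)$ and of the report in $\Pi$. The mode has multiplier zero on winning leaves, and at most $1-\theta_m(e-\gamma/4)+2/N$ elsewhere. Its price is at most $\max\{3\theta_0^2,4N^{-3}\}\le4^{-m}$.

In the second mode, apply Lemma \ref{lem:swap}(c) with the same tables, $\nu=1$, $\tau=\theta_m$ and $\delta=\delta_{m+1}$. By \eqref{eq:eps}, this mode has multiplier $1-\theta_m(e'-e-3\delta_{m+1})$ and price $4^{-m}$.

On a winning leaf, the average of the two multipliers is at most $(1+2\theta_m)/2$, which is below the required bound. Every other accepting leaf has $e'>\gamma$, and its average is at most
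\[1-\frac{\theta_m}{2}\Big(e'-\frac\gamma4-3\delta_{m+1}\Big)+\frac1N\le1-\frac{\theta_m\gamma}{4}=1-\frac{\gamma^2}{400}.\qedhere\]
\end{proof}

\subsection{The Reduction}\label{sec:final}

We stack blocks whose lengths decrease geometrically towards the leaves. Let $r$ be a constant with $(1-\gamma^2/400)^r\le1/4$. Let $T_0$ be a single node, and let $\calT_0$ always return that node. For $m\ge1$, define
\[T_m=\underbrace{B_m\circ\dots\circ B_m}_{r}\circ\,T_{m-1},\qquad\calT_m=\underbrace{\calB_m\circ\dots\circ\calB_m}_{r}\circ\,\calT_{m-1}.\]

\begin{lemma}\label{lem:stack}
Let $N^{9/10}\le2^m\le N$. Then:
\begin{enumerate}[label=(\alph*)]
\item $T_m$ has $O(2^m)$ levels. It can be built, and $\calT_m$ can be sampled, in time $(2N/2^m)^{O(2^m)}$.
\item If $C$ is satisfiable, some strategy of $T_m$ meets every outcome of $\calT_m$.
\item If $C$ is unsatisfiable, every subtree $S$ satisfies $\Pr(\calT_m\cap S\ne\emptyset)\le2\cdot4^{-m}\mu(S)$.
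\end{enumerate}
\end{lemma}

\begin{proof}
The block $B_j$ has $3\cdot2^j-1+R$ levels, so $T_m$ has $O(2^m+mR)=O(2^m)$ levels. The recursion for $M_j(X)$ uses $M_i$ exactly $2^{j-i}$ times, on sets of size $16N2^{i-j}$. The logarithm of the number of leaves of $M_j(X)$ is therefore at most
\[\sum_{i=0}^j2^{j-i}(t_i+1)\big(i+\log(32N/2^j)\big)=O\big(2^j\log(2N/2^j)\big).\]
Summing over all blocks gives $O(2^m\log(2N/2^m))$, and the $rm$ copies of $\Pi$ add $O(mN^{7/8})=O(2^m)$. Once $\Pi$ is constructed, building the tree and sampling the probe take time polynomial in the size of the tree. This proves (a).

For (b), take the table and the strategy of Lemma \ref{lem:proof}(a). Answer according to this table at every tuple level, and follow this strategy in every copy of $\Pi$. Each free probe meets the corresponding part of the resulting strategy, and so does each swap test, by Lemma \ref{lem:swap}(a). Mixtures and compositions preserve this property. No leaf of the strategy is deleted, since it is accepted in every copy of $\Pi$.

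For (c), we show by induction that $\calT_j$ has multiplier $4^{-j}$ and price $4^{-j}$ at every $z$. This is clear for $j=0$. By Lemma \ref{lem:block} and Proposition \ref{prop:rules}(c), the composition of $r$ copies of $\calB_j$ has multiplier $1/4$ and price $4^{-j}$. Composing it with $\calT_{j-1}$ completes the induction. When $z$ indicates the leaves in $S$, we get $\Phi_{\calT_m}(z)\le4^{-m}\mu(S)$, and \eqref{eq:hit} gives (c).
\end{proof}

Lemma \ref{lem:stack} provides one logarithmic factor of the gap. The other one comes from set cover.

\begin{lemma}\label{lem:reduction}
There is an absolute constant $c_1>0$ with the following property. Let $2\le D\le N^{1/10}$ and $H=\lceil(N/D)\log D\rceil$. In randomized time $2^{O(H)}$ one can compute a number $B$ and a unit-cost tree instance with $n$ nodes and $n$ groups, where $2^H\le n\le2^{O(H)}$, such that:
\begin{enumerate}[label=(\alph*)]
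\item If $C$ is satisfiable, then $\opt\le B$.
\item If $C$ is unsatisfiable, then $\opt\ge c_1B\log^2n/\log D$ with probability at least $0.99$. Here $\opt=\infty$ if some group is empty.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $m$ with $N/D\le2^m<2N/D$. Apply Lemma \ref{lem:sc} with $\ell=H$ to obtain $K$ and subsets $U_1,U_2,\dots$ of a universe $U$. Since $C$ is shallow and $H\ge N^{9/10}$, this takes time $2^{O(H)}$, and so does the construction of $T_m$. Create a new root, and attach to it one copy of $T_m$ for each set $U_i$. The edge above a node $v$ of a copy costs $\mu(v)$. Let $n_0$ be the number of nodes. For every $x\in U$, sample $4|U|n_0$ groups independently. Each is the union of independent samples of $\calT_m$ in the copies $i$ with $x\in U_i$. Let $B$ be $K$ times the weight of a strategy of $T_m$, so that $B=O(2^mK)$.

If $C$ is satisfiable, take the strategy of Lemma \ref{lem:stack}(b) in the copies of $K$ sets that cover $U$. This solution costs $B$ and meets every group.

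Suppose that $C$ is unsatisfiable, and fix a subtree $S$ of cost at most $4^{m-1}HK$. Let $p_i$ be the probability that a sample of $\calT_m$ in copy $i$ meets $S$. Lemma \ref{lem:stack}(c) gives $\sum_ip_i\le HK/2$. Select every set $U_i$ independently with probability $p_i$. With probability at least $1/2$ we select at most $HK$ sets, and these do not cover $U$. Hence some $x\in U$ satisfies
\[\prod_{i:\,x\in U_i}(1-p_i)\ge\frac1{2|U|}.\]
The left side is the probability that a group sampled for $x$ misses $S$. So $S$ is feasible with probability at most $\exp(-2n_0)$. A union bound over the at most $2^{n_0}$ subtrees shows that, with probability at least $0.99$,
\[\opt/B=\Omega(2^mH)=\Omega(H^2/\log D).\]

Finally, multiply all costs and $B$ by the reciprocal of the weight of a leaf. The costs become integers bounded by $n_0$, and we subdivide each edge into unit edges. By adding useless leaves and repeating groups, we make the numbers of nodes and groups equal to a common value $n$ with $2^H\le n\le2^{O(H)}$. None of these steps changes $\opt/B$.
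\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider an algorithm with running time $O(n^q)$ and ratio less than $c_1\log^2n/\log D$. Run it on the instance of Lemma \ref{lem:reduction}, and accept if it returns a feasible solution of cost less than $c_1B\log^2n/\log D$. This decides the satisfiability of $C$ with bounded error in time $2^{O(qH)}$.

Let $D=q^a$ for a constant $a\ge2$. For every $q\ge2$ we have $q\log D/D\le a2^{2-a}$. Hence we can choose $a$, depending only on $\varepsilon_0$, so that the time is $O(2^{\varepsilon_0N/16})$. This contradicts Hypothesis \ref{hyp}, even after accounting for the padding of $N$. The theorem thus holds for any $c<c_1/a$. Its last statement follows because $n\ge2^H$ tends to infinity with $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sh}]
Suppose that a polynomial-time algorithm has ratio $a\log^2n/\log\log n$ for a constant $a$. A 3-CNF formula on $N$ variables has a circuit of depth $O(\log N)$. Apply Lemma \ref{lem:reduction} with $D=N^\zeta$, where $\zeta=\min\{1/10,c_1/(2a)\}$. Since $\log\log n\ge\log H\ge0.9\log N$, the ratio is less than $c_1\log^2n/\log D$. As in the previous proof, we decide satisfiability in randomized time $2^{O(N^{1-\zeta}\log N)}$, which contradicts the hypothesis.
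\end{proof}

\section{The Matching Algorithm}\label{sec:alg}

We merge consecutive levels of a balanced decomposition and round a lifted linear program from the root down. This technique appears in the work of Grandoni, Laekhanukit and Li \cite{GLL19} on directed Steiner tree and of Cohen-Addad, M\"omke and Verdugo \cite{CMV21} on sparsest cut. The coverage bound is of the type introduced in \cite{GKR00}.

\begin{proof}[Proof of Theorem \ref{thm:alg}]
Discard the groups that contain the root, and identify every other node with the edge above it. A \emph{piece} is a connected set of edges, and its \emph{top} is its node closest to the root. A piece with at least two edges splits into two pieces, each with at most two thirds of its edges. Split the input tree recursively down to single edges, and merge every $\lfloor\log q\rfloor$ consecutive levels of splits. The resulting hierarchy has depth $h=O(\log n/\log q)$, and each piece has at most $q$ children.

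We build a decision tree with \emph{piece nodes} and \emph{choice nodes}. Its root is a piece node for the whole tree. A piece node for a single edge is \emph{final}. Any other piece node, for a piece $P$, has one choice child for each admissible set of children of $P$. That choice node \emph{marks} the members of the set, and has one piece child for each of them. A set is \emph{admissible} if it includes every child of $P$ that contains an edge on the path from the root to the top of a marked piece. Here we count the marks of this choice and of its ancestors. The decision tree has $(q2^q)^{O(h)}=n^{O(q)}$ nodes.

A \emph{realization} contains the root, one child of each of its non-final piece nodes, and all children of each of its choice nodes. It buys the edges of its final nodes. Every solution is bought by a realization, namely the one that marks the pieces meeting it. Conversely, suppose that a realization buys $e$, and that $e'$ lies on the path from the root to $e$. Let $P$ be the smallest piece of the hierarchy that contains both. The child of $P$ containing $e$ is marked, connected and avoids $e'$, so $e'$ lies on the path to its top. Admissibility then marks all pieces containing $e'$ from this choice on, and $e'$ is bought. Hence the bought edges form a tree containing the root.

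Consider variables $0\le f^g_u\le x_u$ for all nodes $u$ of the decision tree and all groups $g$, with $x_u=f_u^g=1$ at the root. At a non-final piece node, $x_u$ is the sum of $x$ over the children. At a choice node, all children have the value $x_u$. At a final node, $f^g_u=0$ unless its edge is in $g$. At every other node, $f^g_u$ is the sum of $f^g$ over the children. We minimize the sum, over final nodes $u$, of $x_u$ times the cost of the edge of $u$. The optimum of this linear program is at most $\opt$.

Sample a realization by choosing the child $u'$ of a piece node $u$ with probability $x_{u'}/x_u$. Each node $u$ appears with probability $x_u$, so the expected cost is at most $\opt$. We claim that if a piece node $u$ appears and has at most $j$ levels of choices below it, then $g$ is met in its subtree with probability at least $f^g_u/((j+1)x_u)$. This is clear at final nodes. At a choice child $u'$ of $u$, put $\varphi=f^g_{u'}/x_{u'}\le1$. The children of $u'$ are rounded independently, so by induction $g$ is met with probability at least
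\[1-\exp(-\varphi/j)\ge\frac{\varphi}{j+\varphi}\ge\frac{\varphi}{j+1}.\]
Averaging over $u'$ proves the claim. Each group is thus met with probability at least $1/(h+1)$. By a union bound and Markov's inequality, the union of $\lceil(h+1)\ln(6k)\rceil$ independent realizations is feasible and costs $O(h\log k)\cdot\opt$ with probability at least $2/3$.
\end{proof}

\end{document}
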